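\documentclass{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}\def\C{\mathbb C}\def\K{\mathbb K}\def\E{\mathbb E}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\cP{\mathcal P}\def\cE{\mathcal E}\def\cK{\mathcal K}
\def\eps{\varepsilon}\def\Re{\mathop{\rm Re}}\def\tr{\mathop{\rm tr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sub}[1]{\par\smallskip{\bf #1}}
\newcommand{\parag}[1]{\par\medskip{\large\bf #1}\par\medskip}
\newcommand{\stat}[1]{\par\smallskip{\sc #1}}
\def\qed{\hfill$\square$\par\smallskip}

\begin{document}

\begin{center}
{\Large\bf Zeros and large $N$ expansions of spherical integrals
over Rayleigh triangles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\begin{quotation}
Integration over Rayleigh triangles extends the
Harish-Chandra--Itzykson--Zuber integral and the spherical functions of
${\rm GL}(N,\K)$ from $\theta=\dim\K/2$ to all $\theta>0$. We prove that
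the first function does not vanish if its two arguments lie in complex
discs whose radii satisfy $rR\le c(1+\theta N)$, where $c$ is an absolute
constant. Up to the value of $c$, this is best possible for every $N$ and
$\theta$. A similar theorem holds for the second function, and in
particular for the Jack polynomials.

We deduce that, in a fixed complex domain, the logarithms of both
functions have complete asymptotic expansions in $1/N$ and
$1/(\theta N)$. The coefficients are analytic and do not depend on
$\theta$.
\end{quotation}}

\sub{0.1. Spherical integrals and their interpolation.}
Let $\K$ be $\R$, $\C$ or $\mathbb H$, and let $\theta=\dim\K/2$. For real
diagonal matrices $a$, $x$ of order $N$, consider the
Harish-Chandra--Itzykson--Zuber integral
\begin{equation}
\int_{{\rm U}(N,\K)}\exp\bigl(\Re\tr\, x\,g\,a\,g^{-1}\bigr)\,dg .\tag{0.1}
\end{equation}
The integrand depends only on the traces of the left upper blocks of
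$gag^{-1}$. The eigenvalues of these blocks form a Rayleigh triangle, and
$\K$ enters their joint density only through $\theta$; see
\cite[Proposition 1.1]{Ner}. Hence (0.1) makes sense for every $\theta>0$.
The result is the multivariate Bessel function. The same procedure, applied
to the spherical functions of ${\rm GL}(N,\K)$, gives the Jack polynomials
and the Heckman--Opdam functions \cite{OO}.

A central question about (0.1), going back to Itzykson and Zuber
\cite{IZ}, is its behavior as $N\to\infty$ with $a$ of order $N$. Each
Taylor coefficient of its logarithm has an expansion in $1/N$, and these
expansions count branched coverings of the sphere. To pass from the Taylor
coefficients to the function itself, we must know that the logarithm is
holomorphic in a domain that does not shrink as $N$ grows. In other words,
we must locate the complex zeros. The modulus of the integrand ranges
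between $e^{-CN^2}$ and $e^{CN^2}$ and its phase oscillates, so this is a
question about cancellations.

\sub{0.2. Purposes of the paper.} We do two things:

--- we find, up to an absolute constant, the size of the zero-free domain
of the interpolated integral (0.1), for all $N$ and $\theta$ at once;

--- we prove the complete large $N$ expansion in a complex domain, and
show that each of its terms is a polynomial in the reciprocal of the
dimension of the ground field.

The zero-free theorem and the expansion are also proved for the
Heckman--Opdam functions. Only the series $A$ is considered, and our
numerical constants are far from optimal.

\sub{0.3. Earlier work.}
The formal expansion for $\theta=1$ is due to Collins \cite{Col} and to
Goulden, Guay-Paquet and Novak \cite{GGN}. For its dependence on $\theta$,
see Zuber \cite{Zub} and Bonzom, Chapuy and Do\l\k{e}ga \cite{BCD}.

For {\it real} arguments, the leading term was found by Guionnet and
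Zeitouni \cite{GZ} for $\theta=1/2,\,1$, and by Huang and McSwiggen
\cite{HM} for more general $\theta$. For small real arguments, it was
identified with the sum of the formal series in \cite{CGM}. For $\theta=1$,
all orders were obtained in \cite{GN}. These proofs use positivity of the
integrand. For $x$ of bounded rank, see \cite{Cue}.

The problem for {\it complex} arguments was posed for $\theta=1$ in
\cite{GGN}. Novak's preprints \cite{Nov} present a solution for $\theta=1$
based on Schur function expansions, and we claim no priority in that case.
For $\theta=0$ the integral becomes a permanent, and its nonvanishing is a
theorem of Barvinok \cite{Bar}. We know of no such result for any other
value of $\theta$, even for the orthogonal group.

Our proof borrows three ideas: the exponential ansatz of Kirkwood and
Thomas \cite{KT}, Broder's marking argument for random transpositions
\cite[Chapter 4]{Dia}, and the polynomial method of Chen, Garza-Vargas,
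Tropp and van Handel \cite{CGTV}.

\parag{\S\,1. Main results}

\sub{1.1. Two integrals over Rayleigh triangles.}
Throughout, $N\ge2$. A Rayleigh triangle is an array $\lambda_{jk}$, where
$1\le k\le j\le N$, such that
$\lambda_{(j+1)k}\le\lambda_{jk}\le\lambda_{(j+1)(k+1)}$. Fix its last row
$a$. Let $\mu_a$ be the probability measure on the other rows whose density
is proportional to
$$
\prod_{j=1}^{N-1}
\frac{\prod_{k\le j,\ p\le j+1}|\lambda_{jk}-\lambda_{(j+1)p}|^{\theta-1}}
{\prod_{k<l\le j}(\lambda_{jl}-\lambda_{jk})^{2\theta-2}} .
$$
Let $d_j=\sum_k\lambda_{jk}-\sum_k\lambda_{(j-1)k}$; these numbers play the
role of diagonal matrix entries. Let $\rho_j=\theta(N+1-2j)/2$. Put
\begin{align}
B_a(x)&=\int\exp\Bigl(\sum_{j=1}^N x_jd_j\Bigr)\,d\mu_a,\tag{1.1}\\
F_{s+\rho}(x)&=\int\prod_{j=1}^N
(\lambda_{j1}\cdots\lambda_{jj})^{s_j-s_{j+1}}\,d\mu_{e^x},
\qquad s_{N+1}=0.\tag{1.2}
\end{align}
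These are the Bessel and the Heckman--Opdam functions of type $A$; see
\cite{OO}, \cite{Cue}. For $\theta=1/2,\,1,\,2$, the function (1.1) equals
(0.1). For a partition $\nu$, the function $F_{\nu+\rho}(x)$ is the
normalized Jack polynomial $P_\nu(e^x;\theta)/P_\nu(1,\dots,1;\theta)$.

Both functions continue analytically to complex arguments and to
$\theta=0$. The proofs use their standard description by Dunkl and
Cherednik operators, which is recalled in 4.1.

\sub{1.2. Zeros.} Put $c=2^{-16}$.

\stat{Theorem 1.1.} {\it Let $\theta\ge0$. Let $a_1,\dots,a_N$ lie in a
complex disc of radius $r$, and let $x_1,\dots,x_N$ lie in a complex disc of
radius $R$. If
$$ rR\le c\,(1+\theta N),$$
then $B_a(x)\ne0$. If in addition $R\le c$, then $F_a(x)\ne0$.}

\smallskip
The order $1+\theta N$ is correct in every regime.

\stat{Proposition 1.2.} {\it For all $N\ge 2$ and $\theta\ge0$ there exist
$a,x\in[-1,1]^N$ and $z\in\C$ such that $|z|\le8(1+\theta N)$ and
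$B_a(zx)=0$.}

\sub{1.3. The large $N$ expansion.}
For $\theta>0$ put
$$
\eps_1=\frac1N,\quad \eps_2=\frac1{\theta N},\qquad
m_k=\frac1N\sum_i\Bigl(\frac{a_i}{\theta N}\Bigr)^k,\quad
m'_k=\frac1N\sum_i x_i^k .
$$
For $M\ge1$, let $R_M=2^{-22}/M$. Let $\cK_M$ be the set of pairs of
complex sequences $(m,m')$ such that $|m_k|\le M^k$ and $|m'_k|\le R_M^k$
for all $k$.

\stat{Theorem 1.3.} {\it Let $W$ be one of the functions $B$, $F$. There
exist series
$$\cE_{jk}(m,m')=\sum_{d\ge1}\cE_{jk,d}(m_1,\dots,m_d;\,m'_1,\dots,m'_d),
\qquad j,k\ge0,$$
whose terms are polynomials independent of $N$ and $\theta$, with the
following properties. They converge uniformly on each $\cK_M$. For all
$p\ge1$, $N\ge2$, $\theta>0$, and all complex $a$, $x$ with
$|a_i|\le M\theta N$ and $|x_i|\le R_M$,
\begin{equation}
\Bigl|\frac{\ln W_a(x)}{\theta N^2}
-\sum_{j+k<p}\cE_{jk}(m,m')\,\eps_1^j\eps_2^k\Bigr|
\le C_p\,(\eps_1+\eps_2)^p .\tag{1.3}
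\end{equation}
The constant $C_p$ depends only on $p$. The branch of the logarithm is
fixed by $\ln W_a(0)=0$.}

\smallskip
For fixed $\theta$, this is an expansion in $1/N$. The coefficient of
$N^{-q}$ is $\sum_{j+k=q}\theta^{-k}\cE_{jk}$, a polynomial in $1/\theta$
of degree at most $q$. In particular, the leading term is the same for all
$\theta$. The estimate is uniform, so $\theta$ may also tend to $0$ or to
$\infty$, provided that $\theta N\to\infty$. For $W=B$, the first two terms
in $x$ are
$$
\frac{\ln B_a(x)}{\theta N^2}=m_1m_1'+
\frac{(m_2-m_1^2)(m_2'-m_1'^{\,2})}{2(1-\eps_1)(1+\eps_2)}+\dots
$$

\sub{1.4. Some consequences.}

\stat{Corollary 1.4.} a) {\it Let $\nu$ be a partition with at most $N$
parts. The Jack polynomial $P_\nu(e^{x_1},\dots,e^{x_N};\theta)$ does not
vanish if}
$$\max_i|x_i|\le c\,\min\Bigl(1,\ \frac{1+\theta N}{\nu_1-\nu_N}\Bigr).$$

b) {\it Let $a$, $x$ be real and lie in intervals of lengths $2r$, $2R$.
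For $d\ge2$, the modulus of the $d$-th cumulant of $\sum x_jd_j$ with
respect to $\mu_a$ is at most}
$$2\,d!\;NrR\,\Bigl(\frac{rR}{c(1+\theta N)}\Bigr)^{d-1}.$$

c) {\it Let $a_1,\dots,a_N$ lie in a disc of radius $r>0$. A nonzero
solution of $\prod_i(d/dx-a_i)\,y=0$ has at most $N-1$ zeros, counted with
multiplicity, in any disc of radius $c(N+1)/r$.}

\smallskip
Statement c) is the case $\theta=1$ of the theorem for $B$. It may be
compared with Tijdeman's bound $3(N-1)+4rR$ for the number of zeros in a
disc of radius $R$, see \cite{Tij}.

\sub{1.5. Conjecture.}
We expect that $B_a(x)\ne0$ whenever $rR\le\theta N/4$, but we cannot prove
this. The constant $1/4$ could not be increased. Indeed, for $N=2$,
$a=(r,-r)$ and $x=(iR,-iR)$, the function $B_a(x)$ is proportional to
$(2rR)^{1/2-\theta}J_{\theta-1/2}(2rR)$, and the first positive zero of
$J_{\theta-1/2}$ is asymptotic to $\theta$ as $\theta\to\infty$.

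\sub{1.6. Method and plan.}
Along a ray, $B$ and $F$ are averages of solutions of a linear differential
equation on the symmetric group. This equation is the heat equation for
random transpositions with a complex potential. We seek its solution in the
form $e^Uh$, where $U$ is a sum of terms depending on at most $N/2$ values
of the permutation. Terms depending on more values cannot be controlled in
this way, so they are moved into the equation for $h$. That equation is
linear, and there the spectral theory of $S_N$ controls them.

The necessary estimates are collected in \S\,2. In \S\,3 we prove a general
nonvanishing theorem for such equations. In \S\,4 we deduce Theorem 1.1,
Proposition 1.2 and Corollary 1.4. Theorem 1.3 is proved in \S\,5.

\parag{\S\,2. Functions on the symmetric group}

\sub{2.1. Notation.}
We consider complex functions on $S_N$. The mean is denoted by $\E$, and
$\|\cdot\|_2$, $\|\cdot\|_\infty$ are the norms for the uniform probability
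measure. A transposition $\alpha=(ij)$ is identified with the set
$\{i,j\}$. Put
$$
(s_\alpha f)(w)=f(w\alpha),\qquad \nabla_\alpha=s_\alpha-1,\qquad
L=\frac1N\sum_\alpha\nabla_\alpha .
$$
For $S\subset\{1,\dots,N\}$, let $\cF_S$ be the space of functions that
depend only on $w(i)$, $i\in S$. Let $\E_S$ be the conditional expectation
onto $\cF_S$. We have $s_\alpha\cF_S=\cF_{\alpha(S)}$. The operator
$\nabla_\alpha$ vanishes on $\cF_S$ unless $\alpha$ meets $S$, and at most
$N|S|$ transpositions meet $S$.

We fix the numbers
$$
n=\lfloor N/2\rfloor,\qquad \ell=\lfloor N/4\rfloor,\qquad
\Lambda=2^{3N/2},\qquad \kappa=1/50 .
$$
They satisfy
\begin{equation}
16^\ell\,2^{N/2}\le\Lambda,\qquad 16^{n+1}\ge4^{N+1}\ge2N\Lambda.\tag{2.1}
\end{equation}

\sub{2.2. Action of $L$.}

\stat{Lemma 2.1.} {\it Let $\Phi\in\cF_S$ and $|S|=k$. Then
\begin{equation}
L\Phi=\frac{N-k+1}N\sum_{i\in S}(\E_{S\setminus i}\Phi-\Phi)
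+\frac1N\sum_{\alpha\subset S}(s_\alpha\Phi-\Phi).\tag{2.2}
\end{equation}
Let $1\le k\le n$, and let $\eta>0$ be small. Then {\rm (2.2)} gives a
decomposition $(1+\eta L)\Phi=\Phi'+\sum_{i\in S}\Phi'_i$, where
$\Phi'\in\cF_S$ and $\Phi'_i\in\cF_{S\setminus i}$. For each of the norms
$\|\cdot\|_2$, $\|\cdot\|_\infty$,}
$$
16^k\|\Phi'\|+16^{k-1}\sum_{i\in S}\|\Phi'_i\|
\le\Bigl(1-\frac{15}{32}\,\eta k\Bigr)\,16^k\|\Phi\| .
$$

{\sc Proof.} Given the values of $w$ on $S\setminus i$, the value $w(i)$ is
uniformly distributed among the $N-k+1$ remaining ones. Hence
$$(N-k+1)\,\E_{S\setminus i}\Phi=\Phi+\sum_{j\notin S}s_{(ij)}\Phi,$$
and this gives (2.2). Put $q=(N-k+1)/N$; then $q\ge1/2$. The $s_\alpha$ are
isometries and the $\E_{S\setminus i}$ are contractions. Therefore
$\|\Phi'\|\le(1-\eta qk)\|\Phi\|$ and $\|\Phi'_i\|\le\eta q\|\Phi\|$.\qed

For $0\le d\le N$, let $\cL_d$ be the sum of the spaces $\cF_S$ with
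$|S|=d$.

\stat{Lemma 2.2.} a) {\it The space $\cL_d$ is $L$-invariant. Each nonzero
eigenvalue of $-NL$ on it has the form $kN-l$, where $k$, $l$ are integers,
$1\le k\le d$ and $0\le l\le k(k-1)$.}

b) {\it On the orthogonal complement of $\cL_d$ we have $-L\ge(d+1)/2$.}

c) {\it Every $g\in\cL_d$ can be written as $\sum_{|S|=d}\Psi_S$, where
$\Psi_S\in\cF_S$ and $\sum\|\Psi_S\|_2\le2^{N/2}\|g\|_2$.}

\smallskip
{\sc Proof.} In the right regular representation, $\cF_S$ is the space of
vectors fixed by the permutations of the complement of $S$. By the
branching rule, $\cL_d$ is therefore the sum of the isotypic components
$V_\nu$ with $\nu_1\ge N-d$. On $V_\nu$, the operator $-NL$ is the scalar
$\binom N2-{\rm ct}(\nu)$, where ${\rm ct}(\nu)=\sum_{(i,j)\in\nu}(j-i)$;
see \cite[Chapter 3]{Dia}.

a) For $\nu=(N-k,\sigma)$, this scalar is $kN-\binom k2-{\rm ct}(\sigma)$,
and $|{\rm ct}(\sigma)|\le\binom k2$.

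b) We have ${\rm ct}(\nu)\le\sum\binom{\nu_i}2\le N(\nu_1-1)/2$. Hence
$-L\ge(N-\nu_1)/2$ on $V_\nu$.

c) The operator $T=\sum_{|S|=d}\E_S$ comes from a central element of the
group algebra, so it is a scalar on each irreducible representation $V$
that occurs in $\cL_d$. Its trace on $V$ is $\sum_S\dim\E_SV$. This is at
least $\dim V$, because the subspaces $\E_SV$ span $V$. Thus $T\ge1$ on
$\cL_d$. Put $\Psi_S=\E_ST^{-1}g$. Then $\sum\Psi_S=g$ and
$$\sum\|\Psi_S\|_2^2=\langle g,T^{-1}g\rangle\le\|g\|_2^2 .$$
There are at most $2^N$ sets $S$, and we apply the Cauchy inequality.\qed

\sub{2.3. The algebra of families.}
A {\it family} is a collection $\Phi=(\Phi_S)$ of functions
$\Phi_S\in\cF_S$, indexed by all subsets $S$. Its {\it sum} is the function
$\sum_S\Phi_S$. We multiply families by the rule
$$(\Phi\Psi)_U=\sum_{S\cup T=U}\Phi_S\Psi_T .$$
A transposition acts by $(s_\alpha\Phi)_{\alpha(S)}=s_\alpha\Phi_S$. The
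operator $L$ acts by formula (2.2), where the terms $\E_{S\setminus i}\Phi_S$
receive the index $S\setminus i$ and all other terms receive the index $S$.
Passing to the sum respects these three operations.

Put
$$
\|\Phi\|=\sum_S16^{|S|}\|\Phi_S\|_\infty,\qquad
\|\Phi\|_{(p)}=\sum_{S\ni p}16^{|S|}\|\Phi_S\|_\infty .
$$
Then
\begin{equation}
\|\Phi\Psi\|\le\|\Phi\|\,\|\Psi\|,\qquad
\|\Phi\Psi\|_{(p)}\le\|\Phi\|_{(p)}\|\Psi\|+\|\Phi\|\,\|\Psi\|_{(p)}.
\tag{2.3}
\end{equation}
We also write
$$
A(\Phi)=\max_p\|\Phi\|_{(p)},\qquad
A'_p(\Phi)=\sum_{S\ni p}|S|\,16^{|S|}\|\Phi_S\|_\infty .
$$
Note that $A'_p(\Phi)\ge\|\Phi\|_{(p)}$.

\stat{Lemma 2.3.} {\it Let $A=A(\Phi)\le1/400$. Let $b_\alpha\in\cF_\alpha$
satisfy $|b_\alpha|\le2^{-15}$, and regard $b_\alpha$ as a family with the
single index $\alpha$. Put
$$
Q(\Phi)=\frac1N\sum_\alpha
\Bigl((1+b_\alpha)\bigl(e^{\nabla_\alpha\Phi}-1\bigr)-\nabla_\alpha\Phi\Bigr).
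$$
Then $\|(1+b_\alpha)e^{\nabla_\alpha\Phi}-1\|\le\kappa$ for all $\alpha$,
and}
$$
\|Q(\Phi)\|\le2\kappa NA,\qquad
\|Q(\Phi)\|_{(p)}\le\kappa\,\bigl(2A'_p(\Phi)+8A\bigr).
$$

{\sc Proof.} Put $X_\alpha=\nabla_\alpha\Phi$, $\beta=4A$ and $b=2^{-7}$.
Only sets that meet $\alpha$ contribute to $X_\alpha$, so
$\|X_\alpha\|\le\beta$. Also $\|b_\alpha\|\le b$. The first claim follows
from
$$(1+b)e^\beta-1\le\kappa .$$

Write the $\alpha$-th summand of $NQ$ as
$Q_\alpha=(e^{X_\alpha}-1-X_\alpha)+b_\alpha(e^{X_\alpha}-1)$. By (2.3),
$$
\|Q_\alpha\|\le\beta(e^\beta-1)+b\beta e^\beta\le\kappa\beta .
$$
This gives the bound for $\|Q\|$. Again by (2.3),
$$
\|Q_\alpha\|_{(p)}\le\|X_\alpha\|_{(p)}\,(e^\beta-1+be^\beta)
+\|b_\alpha\|_{(p)}(e^\beta-1)
\le\kappa\|X_\alpha\|_{(p)}+\kappa\beta\,\mathbf 1_{p\in\alpha}.
$$
Fewer than $N$ transpositions contain $p$, and each of them contributes at
most $2\kappa\beta=8\kappa A$. If $p\notin\alpha$, then
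$$
\|X_\alpha\|_{(p)}\le
2\sum_{S\ni p,\ S\cap\alpha\ne\emptyset}16^{|S|}\|\Phi_S\|_\infty .
$$
The sum of the right side over $\alpha$ is at most $2NA'_p(\Phi)$.\qed

\sub{2.4. A seminorm.}
Let $\cH$ be the orthogonal complement of $\cL_\ell$. For a function $g$,
consider all decompositions
\begin{equation}
g={\rm const}+\sum_{1\le|S|\le n}\Psi_S+H,\qquad
\Psi_S\in\cF_S,\quad H\in\cH.\tag{2.4}
\end{equation}
Define $\nn g$ as the infimum of
$$\sum_S16^{|S|}\|\Psi_S\|_2+\Lambda\|H\|_2$$
over these decompositions. This seminorm vanishes on constants.

\stat{Lemma 2.4.} a) $\|g-\E g\|_2\le\nn g\le2\Lambda\|g\|_2$.

b) {\it Let $\varphi$ be the sum of a family $\Phi$, and let $\Psi\in\cF_T$,
where $T$ is arbitrary. Then}
$\nn{\varphi\Psi}\le\|\Phi\|\,16^{|T|}\|\Psi\|_2$.

\smallskip
{\sc Proof.} a) The left inequality is the triangle inequality. For the
right one, split $g$ into its components in $\cL_\ell$ and $\cH$. Apply
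Lemma 2.2c to the first component and use (2.1).

b) For any set $U$ and any $f\in\cF_U$, we have $\nn f\le16^{|U|}\|f\|_2$.
If $|U|\le n$, this holds by definition. If $|U|>n$, it follows from a) and
(2.1). Apply it to each $\Phi_S\Psi\in\cF_{S\cup T}$.\qed

The next lemma is the key point. A complex perturbation of the jump rates,
of a size independent of $N$, does not destroy contraction in this
seminorm.

\stat{Lemma 2.5.} {\it Suppose that each function $\tau_\alpha-1$ is the
sum of a family of norm at most $\kappa$. Put
$\cP=\frac1N\sum_\alpha(\tau_\alpha-1)\nabla_\alpha$. Then, for all $g$ and
all sufficiently small $\eta>0$,}
$$
\nn{(1+\eta L+\eta\cP)g}\le(1-\eta/6)\,\nn g,\qquad
|\E\,\cP g|\le\kappa\,\nn g .
$$

{\sc Proof.} The operators $L$ and $\cP$ annihilate constants. So it
suffices to examine each of the other terms of (2.4).

Let $\Psi\in\cF_S$ with $1\le k=|S|\le n$. At most $Nk$ transpositions
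contribute to $\cP\Psi$. By Lemma 2.4b,
$\nn{\cP\Psi}\le2\kappa k\,16^k\|\Psi\|_2$. Together with Lemma 2.1, this
gives
$$
\nn{(1+\eta L+\eta\cP)\Psi}\le
\Bigl(1-\eta k\Bigl(\frac{15}{32}-2\kappa\Bigr)\Bigr)16^k\|\Psi\|_2 .
$$

Let $H\in\cH$. By Lemma 2.2b, the function $(1+\eta L)H$ lies in $\cH$ and
has norm at most $(1-\eta N/8)\|H\|_2$. Since $|\tau_\alpha-1|\le\kappa$,
we have $\|\cP H\|_2\le\kappa N\|H\|_2$. By Lemma 2.4a,
$$
\nn{(1+\eta L+\eta\cP)H}\le
\Bigl(1-\eta N\Bigl(\frac18-2\kappa\Bigr)\Bigr)\Lambda\|H\|_2 .
$$
In both cases the coefficient of $-\eta$ is at least $1/6$.

For the second claim, use
$\|\cP\Psi\|_2\le2\kappa k\|\Psi\|_2\le\kappa16^k\|\Psi\|_2$ and
$\|\cP H\|_2\le\kappa\Lambda\|H\|_2$.\qed

\parag{\S\,3. A nonvanishing theorem}

\stat{Theorem 3.1.} {\it Let $\gamma\ge0$. Let $b_\alpha(z)\in\cF_\alpha$
and $v_i(z)\in\cF_{\{i\}}$ depend continuously on $z\in(0,1]$, and let
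$$|b_\alpha|\le2^{-15},\qquad |v_i|\le2^{-15}(1+\gamma).$$
Let $Z(z)$ be a function on $S_N$ such that $Z(z)\to1$ as $z\to0$ and
\begin{equation}
z\,\frac{dZ}{dz}=\frac\gamma N\sum_\alpha(1+b_\alpha)\nabla_\alpha Z
+z\Bigl(\sum_iv_i\Bigr)Z .\tag{3.1}
\end{equation}
Then $\E Z(1)\ne0$.}

\smallskip
The proof occupies the rest of this section. We denote the upper right
derivative by $D^+$.

\sub{3.1. Change of time.}
Put $t=\ln z$. For $t>0$, continue the solution by the equation
$\dot Z=LZ$. Thus, for all real $t\ne0$,
\begin{equation}
\dot Z=\frac{\gamma_t}N\sum_\alpha(1+b_\alpha)\nabla_\alpha Z
+\Bigl(\sum_iV_i\Bigr)Z .\tag{3.2}
\end{equation}
Here $\gamma_t=\gamma$ and $V_i=e^tv_i$ for $t\le0$, while $\gamma_t=1$ and
$b_\alpha=V_i=0$ for $t>0$. The mean $\E Z$ is constant for $t\ge0$. So it
suffices to show that $\E Z\ne0$ for large $t$.

Choose $t_0<0$ such that $\E Z\ne0$ and $\nn Z\le|\E Z|/2$ at time $t_0$.
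This is possible because $Z\to1$ as $t\to-\infty$.

\sub{3.2. The approximate logarithm.}
Let $Q^{\le}$ be the part of the family $Q(\Phi)$ with indices $|S|\le n$.
Let $V$ be the family with terms $V_i$ at the indices $\{i\}$. In the
finite-dimensional space of families with indices $|S|\le n$, we solve the
equation
\begin{equation}
\dot\Phi=\gamma_t\bigl(L\Phi+Q^{\le}\bigr)+V,\qquad\Phi(t_0)=0.\tag{3.3}
\end{equation}

Put $A=A(\Phi(t))$, and suppose that $A\le1/400$. By Lemmas 2.1 and 2.3,
$\|\Phi(t+\eta)\|_{(p)}$ is at most
$$
\|\Phi\|_{(p)}-\eta\gamma_t\Bigl(\frac{15}{32}-2\kappa\Bigr)A'_p(\Phi)
+8\eta\gamma_t\kappa A+16\eta\max_i\|V_i\|_\infty+o(\eta).
$$
Replace $A'_p(\Phi)$ by the smaller number $\|\Phi\|_{(p)}$ and take the
maximum over $p$. Since $15/32-10\kappa>1/4$, we obtain
$$
D^+A\le-\frac{\gamma_t}4A+16\max_i\|V_i\|_\infty .
$$
For $t\le0$ this gives
$$
A(t)\le\frac{2^{-11}(1+\gamma)\,e^t}{1+\gamma/4}\le2^{-9},
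$$
and for $t\ge0$ it gives $A(t)\le2^{-9}e^{-t/4}$. In particular, $A$ never
reaches $1/400$. The constant term $\Phi_\emptyset$ does not enter the right
side of (3.3). Hence the solution exists for all $t\ge t_0$, and
$A(t)\to0$.

\sub{3.3. The equation for the remainder.}
Let $U$ be the sum of $\Phi$, and let $\omega$ be the sum of the discarded
family $Q-Q^{\le}$. By Lemma 2.3 and (2.1),
\begin{equation}
\|\omega\|_\infty\le16^{-n-1}\cdot2\kappa NA\le10^{-4}/\Lambda .\tag{3.4}
\end{equation}
Passing to sums in (3.3), we get
$$
\dot U=\frac{\gamma_t}N\sum_\alpha(1+b_\alpha)(e^{\nabla_\alpha U}-1)
-\gamma_t\omega+\sum_iV_i .
$$
Put $Z=e^Uh$ and $\tau_\alpha=(1+b_\alpha)e^{\nabla_\alpha U}$. We have
$$
e^{-U}\nabla_\alpha(e^Uh)=e^{\nabla_\alpha U}\nabla_\alpha h
+(e^{\nabla_\alpha U}-1)h .
$$
Therefore (3.2) becomes
\begin{equation}
\dot h=\gamma_t\,(Lh+\cP h+\omega h),\qquad h(t_0)=Z(t_0).\tag{3.5}
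\end{equation}
Here $\cP$ is the operator of Lemma 2.5. The hypothesis of that lemma holds
by Lemma 2.3.

\sub{3.4. The remainder stays close to a constant.}
Put $\bar h=\E h$, $u=\nn h$ and $y=u/|\bar h|$. Then $y(t_0)\le1/2$.
Consider a time interval starting at $t_0$ on which $\bar h\ne0$ and
$y\le1$. On it, $\|h\|_2\le|\bar h|+u\le2|\bar h|$. By (3.4) and Lemma 2.4a,
$$
\nn{\omega h}\le4\cdot10^{-4}|\bar h|,\qquad
|\E\,\omega h|\le2\cdot10^{-4}|\bar h| .
$$
Now (3.5), Lemma 2.5 and the identity $\E Lh=0$ give
$$
D^+u\le\gamma_t\Bigl(-\frac u6+4\cdot10^{-4}|\bar h|\Bigr),\qquad
\Bigl|\frac{d\bar h}{dt}\Bigr|\le\frac{\gamma_t}{40}\,|\bar h| .
$$
By the second inequality, $\bar h$ cannot reach $0$ in finite time. The two
inequalities together imply
$$D^+y\le\gamma_t\,(-y/8+10^{-3}).$$
Hence $\bar h\ne0$ and $y\le1/2$ for all $t\ge t_0$.

\sub{3.5. End of the proof.}
We have
$$
\frac{\E Z}{\bar h\,e^{\Phi_\emptyset}}
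=1+\E\Bigl[\bigl(e^{U-\Phi_\emptyset}-1\bigr)\,h/\bar h\Bigr].
$$
Here $\|h/\bar h\|_2\le3/2$ and $\|U-\Phi_\emptyset\|_\infty\le NA(t)\to0$.
So the right side tends to $1$ as $t\to\infty$, and $\E Z\ne0$ for large
$t$.\qed

\parag{\S\,4. Zeros of spherical integrals}

\sub{4.1. Dunkl and Cherednik equations.}
We recall the standard facts; see \cite{Op1}, \cite{Op2}. Let $\sigma_{kl}$
be the operator that interchanges the variables $x_k$ and $x_l$.

The Dunkl kernel $E_a(x)$ is an entire function of $a$ and $x$. It is
invariant under simultaneous permutations of $a$ and $x$, and it satisfies
$E_a(0)=1$ and
$$
\Bigl(\partial_k+\theta\sum_{l\ne k}\frac{1-\sigma_{kl}}{x_k-x_l}\Bigr)E_a
=a_kE_a .
$$
Opdam's function $G_a(x)$ is holomorphic for $|{\rm Im}(x_k-x_l)|<\pi$. It
satisfies $G_a(0)=1$ and, for all $\xi\in\C^N$,
$$
\Bigl(\partial_\xi+\theta\sum_{k<l}
\frac{\xi_k-\xi_l}{1-e^{-(x_k-x_l)}}\,(1-\sigma_{kl})\Bigr)G_a
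=\langle a+\rho,\xi\rangle\,G_a .
$$
The functions $B_a$ and $F_a$ are the averages of $E_a$ and $G_a$ over the
permutations of $x$. Adding a constant to all $a_k$, or to all $x_k$,
multiplies $B$ and $F$ by an exponential. So we may assume that the discs in
Theorem 1.1 are centered at $0$.

\sub{4.2. Deduction of Theorem 1.1.}
For $w\in S_N$, let $x^w$ be the vector with coordinates
$(x^w)_{w(i)}=x_i$. Put
$$Z(z)(w)=E_a(zx^w)\qquad\text{or}\qquad Z(z)(w)=G_a(zx^w).$$
Then $\E Z(z)$ equals $B_a(zx)$ or $F_a(zx)$, respectively. Interchanging
the coordinates $w(i)$ and $w(j)$ of $x^w$ amounts to replacing $w$ by
$w\,(ij)$.

Write the equations of 4.1 at the point $zx^w$, in the direction
$\xi=zx^w$. We obtain (3.1) with $\gamma=\theta N$. For $B$,
$$b_\alpha=0,\qquad v_i(w)=x_i\,a_{w(i)} .$$
For $F$,
$$
b_{(ij)}(w)=g\bigl(\pm z(x_i-x_j)\bigr)-1,\qquad
v_i(w)=x_i\,(a_{w(i)}+\rho_{w(i)}) .
$$
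Here $g(u)=u/(1-e^{-u})$, and the sign is that of $w(j)-w(i)$. Thus
$b_\alpha\in\cF_\alpha$ and $v_i\in\cF_{\{i\}}$.

For $B$ we have $|v_i|\le rR$. For $F$ we have $|v_i|\le R(r+\theta N/2)$.
Since $|g(u)-1|\le|u|$ for $|u|\le1$, we also have $|b_\alpha|\le2zR$. So
the hypotheses of Theorem 3.1 hold in both cases.\qed

\sub{4.3. Upper bounds.}
The operator $L$ generates a semigroup of contractions for the norm
$\|\cdot\|_\infty$. Apply the Gronwall inequality to (3.1). For
$|a_i|\le r$ and $|x_i|\le R$, we get
\begin{equation}
|B_a(x)|\le e^{NrR},\qquad
|F_a(x)|\le e^{NR(r+3\theta N)},\tag{4.1}
\end{equation}
where $R\le1/2$ in the second inequality.

We use these bounds together with the Carath\'eodory inequality. If
$f=\sum_{d\ge1}f_dz^d$ is holomorphic for $|z|\le\zeta$ and $\Re f\le C$
there, then
\begin{equation}
|f_d|\le2C\zeta^{-d}.\tag{4.2}
\end{equation}

\sub{4.4. Deduction of Proposition 1.2.}
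Let $\sum a_i=\sum x_i=0$, and put $v=\sum x_ia_{w(i)}$. Then $Lv=-v$ and
$\E v^2=\sum a_i^2\sum x_i^2/(N-1)$. Expand (3.1) as $Z=\sum Z_dz^d$. This
gives $Z_1=v/(1+\theta N)$ and $2\E Z_2=\E\,vZ_1$. Therefore
\begin{equation}
\ln B_a(zx)=\frac{\sum a_i^2\,\sum x_i^2}{2(N-1)(1+\theta N)}\,z^2+O(z^3).
\tag{4.3}
\end{equation}
Let $a=x$ have $\lfloor N/2\rfloor$ coordinates $1$, the same number of
coordinates $-1$, and at most one coordinate $0$. Then the coefficient in
(4.3) is at least $(N-1)/(2(1+\theta N))$.

Suppose that there are no zeros in the closed disc of radius
$8(1+\theta N)$. Then there are none in a slightly larger disc, of radius
$\zeta$. By (4.1) and (4.2), the coefficient is at most
$2N/\zeta<N/(4(1+\theta N))$. This is a contradiction.\qed

\sub{4.5. Deduction of Corollary 1.4.}
a) The coordinates of $\nu+\rho$ lie in a disc of radius
$(\nu_1-\nu_N+\theta N)/2$. Apply Theorem 1.1.

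b) Translations of $a$ and $x$ change only the first cumulant. Apply (4.1)
and (4.2) to $\ln B_a(zx)$ with $\zeta=c(1+\theta N)/(rR)$.

c) For $\theta=1$, the Harish-Chandra formula says that $B_a(x)$ is a
nonzero constant times
$$\det(e^{a_ix_j})\Big/\prod_{i<j}(a_j-a_i)(x_j-x_i).$$
This is the determinant of the divided differences of $e^{ax}$ with nodes
$a_1,\dots,a_i$ in $a$ and $x_1,\dots,x_j$ in $x$; the nodes may coincide.
The divided differences in $a$ form a basis of solutions of the equation.
So the determinant vanishes if some nonzero solution has the zeros
$x_1,\dots,x_N$.\qed

\parag{\S\,5. The large $N$ expansion}

Let $W$ be $B$ or $F$. Write
$$
W_a(zx)=\sum_{d\ge0}T_d\,z^d,\qquad
\frac{\ln W_a(zx)}{\theta N^2}=\sum_{d\ge1}f_d\,z^d .
$$
Each $f_d$ is a rational function of $\eps_1$, $\eps_2$ whose degree is
polynomial in $d$. Theorem 1.1 bounds this function on a large set of
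points. These two facts together bound all its derivatives at $0$.

\sub{5.1. Rationality.} Put
$$
\Pi_d=\prod_{j=0}^d\ \prod_{k=1}^d\ \prod_{l=0}^{d^2}
\bigl(j+\theta(kN-l)\bigr).
$$

\stat{Lemma 5.1.} {\it For $N>d^2$, the product $\Pi_dT_d$ is given by a
fixed polynomial in $N$, $\theta$, and the first $d$ power sums of $a$ and
of $x$. Its degree is $O(d^4)$.}

\smallskip
{\sc Proof.} We use the following formulas of \cite{OO}:
$$
B_a(x)=\sum_\nu\frac{P_\nu(a)\,Q_\nu(x)}{(N\theta)_\nu},\qquad
F_{s+\rho}(x)=\sum_\nu\frac{P^*_\nu(s)\,Q_\nu(e^x-1)}{(N\theta)_\nu}.
$$
Here $P_\nu$, $Q_\nu$ are the dual Jack bases, and
$$(N\theta)_\nu=\prod_{(i,j)\in\nu}\bigl(j-1+\theta(N-i+1)\bigr).$$
The shifted Jack polynomial $P^*_\nu$ is a polynomial of weighted degree
$|\nu|$ in the sums $\sum_i\bigl((s_i-\theta i)^k-(-\theta i)^k\bigr)$. Its
coefficients are rational in $\theta$ and do not depend on $N$. The second
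formula is stated in \cite{OO} for partitions $s$. It extends to all $s$,
because $T_d$ is a polynomial in $a$ by (5.1) below.

Since $s_i-\theta i=a_i-\theta(N+1)/2$, the $k$-th of these sums is a
polynomial in $\theta$, $N$ and the power sums of $a$. Its degree in $N$ is
at most $k+1$. Moreover, $(N\theta)_\nu$ divides $\Pi_d$ for $|\nu|\le d$.
Hence $\Pi_dT_d$ is a linear combination of monomials in the power sums.
Its coefficients $c(N,\theta)$ are polynomials in $N$ of degree $O(d^4)$
over the field $\mathbb Q(\theta)$.

Now fix $N>d^2$. Expand $b_\alpha=\sum_{i\ge1}b_{\alpha,i}z^i$ and
$Z=\sum Z_jz^j$ in (3.1). We get
\begin{equation}
(j-\theta NL)Z_j=\Bigl(\sum_iv_i\Bigr)Z_{j-1}
+\theta\sum_{i=1}^j\sum_\alpha b_{\alpha,i}\nabla_\alpha Z_{j-i}.\tag{5.1}
\end{equation}
The operators $v_i$ and $b_{\alpha,i}\nabla_\alpha$ send $\cL_k$ to
$\cL_{k+1}$, so $Z_j\in\cL_j$. The operators on the right side of (5.1) have
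degree at most $1$ in $\theta$. By Lemma 2.2a and induction on $j$, the
function $\Pi_dZ_d$ is a polynomial in $\theta$ of degree $O(d^4)$.

The first $d$ power sums of $N\ge d$ variables are algebraically
independent. So $c(N,\theta)$ is a polynomial in $\theta$ of degree
$O(d^4)$ for every integer $N>d^2$. By Lagrange interpolation in $N$, it is
a polynomial in both variables.\qed

Substitute $N=1/\eps_1$ and $\theta=\eps_1/\eps_2$, and express the power
sums through $m_k$ and $m'_k$. Note that
$$j+\theta(kN-l)=\frac k{\eps_2}\Bigl(1+\frac{j\eps_2-l\eps_1}k\Bigr).$$
The coefficient $f_d$ equals $\eps_1\eps_2$ times a linear combination of
products of at most $d$ factors $T_j$ with $j\le d$. Hence there is an
integer $D=O(d^5)$, $D\ge d^2$, such that
\begin{equation}
f_d=\frac{Y_d(\eps_1,\eps_2;\,m,m')}{q_d(\eps_1,\eps_2)}
\qquad\text{for } N>d^2,\tag{5.2}
\end{equation}
where:

--- $q_d$ is a product of at most $D$ factors of the form
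$1+(j\eps_2-l\eps_1)/k$, with $0\le j\le d$, $0\le l\le d^2$ and $k\ge1$;

--- $Y_d$ is a polynomial in $m_1,\dots,m_d,m'_1,\dots,m'_d$ and a Laurent
polynomial in $\eps_1$, $\eps_2$, with exponents between $-D$ and $D$.

\sub{5.2. Prescribing the moments.}

\stat{Lemma 5.2.} {\it Let $|m_k|\le1$ for $1\le k\le N$. Then there exist
complex numbers $y_1,\dots,y_N$ such that $|y_i|\le5$ and
$\frac1N\sum y_i^k=m_k$ for $1\le k\le N$.}

\smallskip
{\sc Proof.} Put $e(u)=\exp\bigl(-N\sum_{k\le N}m_ku^k/k\bigr)$. Define the
$y_i$ by requiring that $\prod(1-y_iu)$ be the Taylor polynomial of $e$ of
degree $N$. Then they have the required power sums.

The series $e(u)$ is majorized by $(1-u)^{-N}$, whose $k$-th coefficient is
at most $2^{N+k-1}$. For $|u|\le1/5$, the terms of degree greater than $N$
therefore have a sum of modulus at most $\frac13(4/5)^N$. On the other hand,
$|e(u)|\ge(4/5)^N$. So the Taylor polynomial has no zeros in this disc.\qed

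Let $|a_i|\le5M\theta N$ and $|x_i|\le5R_M$. By Theorem 1.1,
$W_a(zx)\ne0$ for $|z|\le2$. By (4.1),
$\ln|W_a(zx)|\le\theta N^2$ in this disc. So (4.2) gives
\begin{equation}
|f_d|\le2^{1-d}\qquad\text{for all }d\ge1,\ N\ge2,\ \theta>0.\tag{5.3}
\end{equation}
By Lemma 5.2, every $(m,m')\in\cK_M$ agrees up to order $N$ with the
moments of some such $a$, $x$. This holds for every $N$ and $\theta$. Hence
\begin{equation}
|Y_d/q_d|\le2^{1-d}\quad\text{for all } (m,m')\in\cK_M,\ \
\eps_1=1/N,\ \ N>d^2,\ \ \eps_2>0.\tag{5.4}
\end{equation}

\sub{5.3. Passing to complex $\eps_1$, $\eps_2$.}
Fix $(m,m')\in\cK_M$, and put $\delta=1/(4D^2)$. If
$|\eps_1|,|\eps_2|\le\delta$, then each factor of $q_d$ differs from $1$ by
at most $1/(2D)$. Hence $1/2\le|q_d|\le2$. By (5.4),
$$|Y_d|\le2^{2-d}\quad\text{for }\eps_1=1/N\le\delta,\quad
0<\eps_2\le\delta .$$
Letting $N\to\infty$, and separately $\eps_2\to0$, we see that $Y_d$
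contains no negative powers of $\eps_1$ or $\eps_2$.

Recall the Markov inequality: a polynomial $P$ of degree at most $D$
satisfies
$$\max|P'|\le(2D^2/\delta)\max|P|\qquad\text{on }[0,\delta].$$
Every point of $[0,\delta]$ lies within $\delta^2$ of some point
$1/N\le\delta$. Therefore, on the square $[0,\delta]^2$,
$$\max|Y_d|\le2^{2-d}+2D^2\delta\max|Y_d| ,$$
that is, $\max|Y_d|\le2^{3-d}$.

Put $\eta_d=\delta/(2D^2)=1/(8D^4)$. Repeated use of the Markov inequality
gives
$$|\partial_1^j\partial_2^kY_d(0,0)|\le2^{3-d}\,\eta_d^{-j-k}.$$
Summing the Taylor series, we get $|Y_d|\le e^22^{3-d}$ on the complex
bidisc $|\eps_1|,|\eps_2|\le\eta_d$. So $Y_d/q_d$ is holomorphic there and
is bounded by $120\cdot2^{-d}$.

Define $\cE_{jk,d}$ as the coefficient of $\eps_1^j\eps_2^k$ in $Y_d/q_d$.
It is a polynomial in the moments, and on $\cK_M$
\begin{equation}
|\cE_{jk,d}|\le120\cdot2^{-d}\,\eta_d^{-j-k}.\tag{5.5}
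\end{equation}
Since $\eta_d^{-1}=O(d^{20})$, the series $\cE_{jk}=\sum_d\cE_{jk,d}$
converges uniformly on $\cK_M$.

\sub{5.4. Deduction of Theorem 1.3.}
Let $a$, $x$ be as in the theorem, and put $\eps=\eps_1+\eps_2$. We claim
that, for every $d$,
\begin{equation}
\Bigl|f_d-\sum_{j+k<p}\cE_{jk,d}\,\eps_1^j\eps_2^k\Bigr|
\le120\,(p+1)\,2^{-d}\Bigl(\frac{2\eps}{\eta_d}\Bigr)^p.\tag{5.6}
\end{equation}

Suppose that $\eps\le\eta_d/2$. Then $N>d^2$, so (5.2) applies. By (5.5),
the left side of (5.6) is at most
$120\cdot2^{-d}\sum_{q\ge p}(\eps/\eta_d)^q$, which is enough.

Suppose that $\eps>\eta_d/2$. Estimate $f_d$ by (5.3), and estimate the
terms of each total degree $q<p$ by (5.5). Each of these $p+1$ quantities is
at most $120\cdot2^{-d}(2\eps/\eta_d)^p$.

Summing (5.6) over $d$, we obtain (1.3) with
$$C_p=120\,(p+1)\,2^p\sum_{d\ge1}2^{-d}\eta_d^{-p}<\infty .$$
\qed

\end{document}
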